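# Tagged particles in Coulomb gases are diffusive at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider infinitely many Brownian particles in $\mathbb R^d$, $d\ge2$, with Coulomb repulsion at inverse temperature $\beta$, in equilibrium. We prove that for every $\beta>0$ a tagged particle converges under diffusive scaling to a non-degenerate Brownian motion. At low temperature the self-diffusion matrix is at least $e^{-C\beta}$. For the Ginibre dynamics, a second argument shows that the self-diffusion constant is at least one half of the free one. This rules out a transition to sub-diffusive motion, and it disproves the published statement that the Ginibre dynamics is sub-diffusive.

## 1. Introduction

We study the system
$$
dX^i_t=dW^i_t+\frac\beta2\lim_{r\to\infty}\sum_{j\ne i,\ |X^i_t-X^j_t|<r}\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^d}\,dt,\qquad i\in\mathbb N, \tag{1.1}
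$$
where the $W^i$ are independent standard Brownian motions in $\mathbb R^d$.

### Previous results

Osada [O12] solved (1.1) for $d=\beta=2$, where the equilibrium state is the Ginibre point process. Strong existence and uniqueness were proved in [OT]. Dynamics for all $d\ge2$ and $\beta>0$ were constructed in [OO].

The central long-time question is how one particle moves. The Kipnis–Varadhan method gives a Brownian scaling limit for reversible systems [KV, DFGW, O98a], but the limiting covariance $D$ may vanish. For short-range hard-core systems in $d\ge2$, it is known that $D>0$ [O98b].

In [O12], Osada announced that tagged particles of the Ginibre dynamics are sub-diffusive, and went on to conjecture a phase transition in $\beta$ for $d=2$. The statement $D=0$ for Ginibre was later published as the main theorem of [O25], with a proof based on the rigidity of the point process.

More recently, Suzuki [Su] found the spectral gap of the *unlabelled* Ginibre dynamics, and Osada and Suzuki [OS] found the tagged-particle limit for the one-dimensional Dyson model at $\beta=2$. To my knowledge, $D>0$ was not known for any Coulomb gas.

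### Results

Let $g(x)=-\log|x|$ if $d=2$, and $g(x)=|x|^{2-d}/(d-2)$ if $d\ge3$. Then $-\Delta g=\kappa\delta_0$ with $\kappa=|S^{d-1}|$. We identify configurations with their counting measures.

**Definition.** A *Coulomb gas* of density $\rho$ and inverse temperature $\beta$ is a random configuration $\omega$, with law $\mu$, together with a random potential $V$, defined up to an additive constant, such that:

* **(G1)** $-\Delta V=\kappa(\omega-\rho)$.
* **(G2)** The law of $(\omega,\nabla V)$ is translation invariant, and $\mathbb E\int_{B_1}|\nabla V|<\infty$.
* **(G3)** Given the other particles, a particle has the Boltzmann density. Precisely, put $V_\eta=V+g*(\eta-\omega)$ when $\eta$ differs from $\omega$ in finitely many points. Then the reduced Campbell measure $\mu^1=\mathbb E\sum_{x\in\omega}\delta_{(x,\omega\setminus x)}$ has the form
$$\mu^1(dx,d\eta)=e^{-\beta V_\eta(x)}\,dx\,\nu(d\eta)$$
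for some $\sigma$-finite measure $\nu$.

Here a configuration is understood to carry its potential. Section 4 shows that $V$ is in fact a function of $\omega$, and that $-\nabla V_\eta(x)$ is the limit of the sums in (1.1). It also shows that ergodic Coulomb gases exist for all $(d,\rho,\beta)$, and that the Ginibre process is one.

**Theorem A.** *Let $d\ge2$, $\rho>0$, $\beta\ge\beta_0>0$, and let $\mu$ be an ergodic Coulomb gas. The construction of [O12] applies to $\mu$ and solves (1.1) for $\mu$-almost every initial configuration. There is a deterministic matrix $D$ with*
$$e^{-C\beta}\,\mathrm{Id}\le D\le \mathrm{Id},\qquad C=C(d,\rho,\beta_0)<\infty,$$
*such that this solution has the following properties.*

1. *Fix a measurable labelling and an index $i$. As $\delta\to0$, the law of $(\delta X^i_{t/\delta^2})_{t\ge0}$ given the initial configuration converges weakly on $C([0,\infty);\mathbb R^d)$, in $\mu$-probability, to Brownian motion with covariance $D$.*
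2. *Let $X$ be a particle started at $0$, with the other particles distributed by the reduced Palm measure. For each $e\in\mathbb R^d$, the quantity $t^{-1}\mathbb E(e\cdot X_t)^2$ decreases to $e\cdot De$ as $t\uparrow\infty$.*

**Theorem B.** *For the Ginibre dynamics ($d=\beta=2$, $\rho=1/\pi$) we have $D=\sigma^2\mathrm{Id}$ with $\frac12\le\sigma^2<1$. In particular, in the setting of part 2 above,*
$$t\le \mathbb E|X_t|^2\le 2t\qquad\text{for all }t\ge0 .$$

Theorem A disproves the conjecture of [O12], read in its context as a transition between diffusive and sub-diffusive motion. It says nothing about static transitions such as crystallization.

Both theorems contradict [O25, Theorem 1.1], which concerns the same process. I have not located the faulty step in that paper, and I use none of its results. For Ginibre, Sections 5 and 7 give two different proofs of non-degeneracy.

### Method

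Exchanging two particles moves the tag and leaves the unlabelled configuration unchanged, so number rigidity does not obstruct it. Exchanges are a classical tool for short-range systems [Sp, O98b].

The difficulty is to control the energy barrier of an exchange when the interaction is not integrable. We show that the barrier has all exponential moments, using only (G1)–(G3). This part adapts Thoma's isotropic averaging and maximum principle ideas [T1, T2].

Theorem B uses a $\bar\partial$-estimate, as do the spectral gap proofs in [Su] (see also [C]). We apply it to the Palm measure in a single angular momentum sector.

## 2. Notation and basic identities

Constants $C$ depend only on $d,\rho,\beta_0$ and on their subscripts, except in Sections 4 and 6, where they may depend on $\beta$. Since $\beta\ge\beta_0$, a constant factor can always be absorbed into $e^{C\beta}$. We write $\tau_x\omega=\{y-x:y\in\omega\}$.

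Fix a smooth, radial, radially nonincreasing probability density $\varphi$ that is positive exactly on $B_1$. Put
$$\varphi_r=r^{-d}\varphi(\cdot/r),\qquad \tilde g=g*\varphi,\qquad h_r=g-g*\varphi_r,\qquad h=h_1 .$$
By Newton's theorem, $h_r$ is radially nonincreasing, positive on $B_r$, and zero elsewhere. Moreover $\int h_r=r^2\int h$, and for every distribution $F$,
$$F-F*\varphi_r=-\kappa^{-1}h_r*\Delta F. \tag{2.1}$$

Let $\Phi=V*\varphi$, $\Phi_\eta=V_\eta*\varphi$ and $c_0=\rho\int h$. Then
$$V_\eta=\Phi_\eta+h*\eta-c_0,\qquad -\Delta\Phi=\kappa(\omega*\varphi-\rho).$$
Taking expectations in the second identity shows that $\omega$ has intensity $\rho$. By (G3), $\omega$ is simple.

For $\mathbf x=(x_1,\dots,x_k)$, define the energy and its short-range part by
$$H(\mathbf x|\eta)=\sum_iV_\eta(x_i)+\sum_{i<j}g(x_i-x_j),\qquad A(\mathbf x|\eta)=\sum_i h*\eta(x_i)+\sum_{i<j}h(x_i-x_j)\ge0 .$$
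Thus
$$H(\mathbf x|\eta)=\sum_i\Phi_\eta(x_i)+\sum_{i<j}\tilde g(x_i-x_j)+A(\mathbf x|\eta)-kc_0. \tag{2.2}$$

Let $\omega^{(k)}$ be the set of $k$-tuples of distinct points of $\omega$. For measurable $G\ge0$,
$$
\mathbb E\sum_{\mathbf x\in\omega^{(k)}}\int G(\mathbf x,\mathbf z,\omega\setminus\mathbf x)\,e^{-\beta[H(\mathbf z|\omega\setminus\mathbf x)-H(\mathbf x|\omega\setminus\mathbf x)]}\,d\mathbf z
=\mathbb E\sum_{\mathbf z\in\omega^{(k)}}\int G(\mathbf x,\mathbf z,\omega\setminus\mathbf z)\,d\mathbf x. \tag{2.3}
$$
Indeed, for $k=1$ both sides equal $\iiint G\,e^{-\beta V_\eta(z)}\,dx\,dz\,d\nu$. The general case follows by moving one particle at a time.

## 3. Exponential moments

**Lemma 3.1.** *For all $\lambda,r>0$ we have $\mathbb E\,e^{\lambda\beta\,\omega(B_r)}\le e^{C_{\lambda,r}\beta}$. The correlation functions satisfy*
$$\rho_k(\mathbf x)\le C_{k,\beta}\exp\Big(-\beta\sum_{i<j}h(x_i-x_j)\Big).$$

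*Proof.* Let the $z_i$ be independent with densities $\varphi(\cdot-x_i)$. Since $g*\varphi*\varphi\le\tilde g$, identity (2.2) shows that the mean of $H(\mathbf z|\eta)$ is at most $H(\mathbf x|\eta)-A(\mathbf x|\eta)+kc_0$. Apply (2.3) to $G(\mathbf x)\prod_i\varphi(z_i-x_i)$ and use Jensen's inequality:
$$\mathbb E\sum_{\mathbf x\in\omega^{(k)}}G(\mathbf x)e^{\beta A(\mathbf x|\omega\setminus \mathbf x)}\le e^{\beta kc_0}\int G(\mathbf x)\,\mathbb E\prod_i\omega*\varphi(x_i)\,d\mathbf x. \tag{3.1}$$

Let $N=\omega(B_{1/4})$, and let $c>0$ be the value of $h$ at radius $1/2$. Take for $G$ the indicator of $(B_{1/4})^k$. Covering $B_2$ by translates of $B_{1/4}$ and using stationarity gives
$$\mathbb E\big[N(N-1)\cdots(N-k+1)\,e^{c\beta k(N-k)}\big]\le C_ke^{\beta kc_0}\,\mathbb EN^k. \tag{3.2}$$

For $k=1$ the right side is finite, so all moments of $N$ are finite. There is an $n_k$, independent of $\beta\ge\beta_0$, such that on $\{N\ge n_k\}$ the random variable on the left is at least $2C_ke^{\beta kc_0}N^k$. Hence $\mathbb EN^k\le n_k^k+\frac12\mathbb EN^k$, that is, $\mathbb EN^k\le2n_k^k$.

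Now (3.2) gives $\mathbb Ee^{c\beta kN}\le e^{C_k\beta}$ for every $k$. Hölder's inequality extends this to larger balls. The bound on $\rho_k$ follows from (3.1). ∎

For $x\in\omega$ and $a\in\mathbb R^d$, put
$$I(x)=\sum_{y\in\omega\setminus x}h(x-y),\qquad m(a)=\min_{x\in\omega}\Big(\varepsilon|x-a|^2+\tfrac12I(x)\Big),\qquad \varepsilon=\frac{\kappa\rho}{8d}.$$
So $m(a)$ is small when a fairly isolated particle lies near $a$.

**Proposition 3.2.** *For all $\lambda>0$ and $R\ge1$,*
$$\mathbb E\,e^{\lambda\beta\, m(0)}\le e^{C_\lambda\beta},\qquad \mathbb E\exp\big(\lambda\beta\operatorname{osc}_{B_R}\Phi\big)\le(2R)^{C_\lambda\beta}.$$

*Proof.* Fix $a\in\mathbb R^d$ and $k\ge1$, and set $Y=\sup_{B_1}\Phi+m(0)-\Phi(a)$. We claim that
$$\mathbb E\,e^{\beta kY/2}\le(2+|a|)^{C_k\beta}. \tag{3.3}$$
To prove this, we find $k$ particles that would each gain energy about $Y$ by moving to $a$.

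*Step 1: almost surely, $\operatorname{osc}_{B_R}\Phi=o(R^2)$.* By Lemma 3.1 and Borel–Cantelli, $\sup_{B_{2R}}\omega*\varphi=O(\log R)$. Let $r=R^{1-1/(2d)}$. On $B_R$, identity (2.1) gives $|\Phi-\Phi*\varphi_r|=O(r^2\log R)$. On the same ball, the ergodic theorem gives
$$|\nabla\Phi*\varphi_r|\le Cr^{-d}\int_{B_{2R}}|\nabla\Phi|=O(R^{1/2}).$$
Thus the oscillation is $O(R^{2-1/d}\log R+R^{3/2})$.

*Step 2: a maximum principle.* By Step 1, the function $\Phi(z)-2\varepsilon|z|^2$ attains its maximum at some point $z_*$. Let $\zeta\ge0$ be the maximum value minus this function. Then
$$\zeta(z_*)=0,\qquad \Delta\zeta=\kappa(\omega*\varphi-\rho/2).$$
By (2.1), for $s\ge1$,
$$0\le\zeta*\varphi_s(z_*)=h_s*(\omega*\varphi-\rho/2)(z_*)\le C\log(2+s)\,\omega(B_{s+1}(z_*))-\tfrac12c_0s^2 .$$
Hence $B_{s+1}(z_*)$ contains at least $k$ particles, for some $s=s(k,d,\rho)$.

Put $r=s+1+\sqrt d$ and $N_q=\omega(B_{5r}(q))$ for $q\in\mathbb Z^d$. Now take $q$ nearest to $z_*$, so that $B_r(q)$ contains at least $k$ particles. On $B_{4r}(z_*)$ we have $|\Delta\zeta|\le C(1+N_q)$. There $\zeta$ differs by at most $C_k(1+N_q)$ from the harmonic extension of its boundary values, which is nonnegative. Since $\zeta(z_*)=0$, Harnack's inequality gives $\zeta\le C_k(1+N_q)$ on $B_r(q)$.

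The maximum value is at least $\sup_{B_1}\Phi-2\varepsilon$. Also $\varepsilon|x|^2+\frac12I(x)\ge m(0)$ for all $x\in\omega$. Therefore every $x\in\omega\cap B_r(q)$ satisfies
$$\Phi(x)+\tfrac12I(x)-\Phi(a)\ge Y+\tfrac\varepsilon2|q|^2-C_k(1+N_q).$$
For each $q\in\mathbb Z^d$ define
$$S_q=\sum_{\mathbf x\in(\omega\cap B_r(q))^{(k)}}\exp\Big(\beta\sum_i\big[\Phi(x_i)+\tfrac12I(x_i)-\Phi(a)\big]\Big).$$
We have shown that
$$e^{\beta kY/2}\le\sum_{q\in\mathbb Z^d}e^{-\beta k\varepsilon|q|^2/4}\,e^{C_k\beta(1+N_q)}\,S_q^{1/2}. \tag{3.4}$$

*Step 3: moving the particles.* Fix $q$. Let $\mathbf x\in(\omega\cap B_r(q))^{(k)}$ and $\eta=\omega\setminus\mathbf x$. We have $\Phi_\eta=\Phi-\sum_j\tilde g(\cdot-x_j)$ and $A(\mathbf x|\eta)\ge\frac12\sum_iI(x_i)$. So (2.2) gives
$$H(\mathbf x|\eta)\ge\sum_i\big[\Phi(x_i)+\tfrac12I(x_i)\big]-C_k .$$
If the $z_i$ are independent with density $\varphi(\cdot-a)$, the mean of $H(\mathbf z|\eta)$ is
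$$k\Phi_\eta(a)+\binom k2\,g*\varphi*\varphi(0)\le k\Phi(a)+C_k\log(2+|q-a|).$$
Apply (2.3) to $\prod_i1_{B_r(q)}(x_i)\varphi(z_i-a)$ and use Jensen's inequality:
$$\mathbb ES_q\le(2+|q-a|)^{C_k\beta}\,|B_r|^k\,\mathbb E(\omega*\varphi(a))^k\le(2+|q-a|)^{C_k'\beta}.$$
Insert this into (3.4), and use Cauchy–Schwarz and Lemma 3.1. The Gaussian factor makes the sum over $q$ converge, and we obtain (3.3).

*Step 4: conclusion.* For $a=0$ we have $Y\ge m(0)$, which gives the first bound. For the second, (2.1) gives $\Phi\ge\Phi*\varphi-c_0$. Cover $B_R$ by $CR^d$ unit balls $B_1(a')$. By Jensen's inequality,
$$e^{\lambda\beta\operatorname{osc}_{B_R}\Phi}\le Ce^{\lambda\beta c_0}\sum_{a'}\int_{B_{R+1}}\exp\Big(\lambda\beta\big[\sup_{B_1(a')}\Phi-\Phi(a)\big]\Big)\,da .$$
Now use stationarity and (3.3) with $k\ge2\lambda$. ∎

## 4. The drift, and existence of Coulomb gases

Under (G1) and (G2) alone, Wiener's ergodic theorem shows that $\nabla V*\varphi_r$ converges almost surely to a random constant vector $\xi$. The convergence is locally uniform, because the gradient of this field is locally $O(1/r)$. Put $\chi(s)=\int_{|z|>s}\varphi$. By (2.1), for $\omega$ and all its finite modifications $\eta$,
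$$-\nabla V_\eta(x)=-\xi+\lim_{r\to\infty}\sum_{y\in\eta}\chi\Big(\frac{|x-y|}r\Big)\frac{x-y}{|x-y|^d},\qquad x\notin\eta. \tag{4.1}$$

For a Coulomb gas, Proposition 3.2 gives $|\nabla\Phi*\varphi_r(0)|\le Cr^{-1}\operatorname{osc}_{B_r}\Phi\to0$ in probability. Hence $\xi=0$, and $V$ is a function of $\omega$.

Let $\mu_0$ be the reduced Palm measure, with expectation $\mathbb E_0$, and put $b(\eta)=-\nabla V_\eta(0)$. In the coordinates $(x,\tau_x\eta)$ we have $\mu^1=\rho\,dx\otimes\mu_0$.

Let $\mathcal C$ be the class of bounded local smooth functions of a configuration whose first and second partial derivatives in the particle positions are bounded. For $f\in\mathcal C$, let $\nabla_yf$ be the gradient in the point $y\in\eta$. Put $\nabla_0f=-\sum_{y\in\eta}\nabla_yf$, which is the gradient in the position of the tagged particle.

**Lemma 4.1.**

1. *$b\in L^p(\mu_0)$ for some $p>2$.*
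2. *The logarithmic derivative of $\mu$ is $\beta b$. That is, $\int\nabla_xU\,d\mu^1=-\beta\int U\,b(\tau_x\eta)\,d\mu^1$ for smooth local test functions $U$ compactly supported in $x$. In particular,*
$$\mathbb E_0\nabla_0f=-\beta\,\mathbb E_0[fb],\qquad f\in\mathcal C. \tag{4.2}$$
3. *$\mathbb E_0|b|^2=\kappa\rho/\beta$.*
4. *The sharply truncated sums in (1.1) converge to $b$ in $\mu_0$-probability.*

*Proof.* (1) For $x\in\omega$ and $\eta=\omega\setminus x$ we have $\nabla V_\eta(x)=\nabla\Phi(x)+\nabla h*\eta(x)$. The first term has all moments, because
$$\sup_{B_1}|\nabla\Phi|\le C\big(1+\operatorname{osc}_{B_2}\Phi+\omega(B_3)\big).$$
For $2<p<\min(3,2+\beta)$, the $p$-th power of the second term is at most $\eta(B_1(x))^2\sum_{y\in\eta}|\nabla h(x-y)|^p$. This is integrable by Lemma 3.1, since $\int|\nabla h|^pe^{-\beta h}<\infty$.

(2), (3) The function $w=e^{-\beta V_\eta}$ lies in $W^{2,1}_{\rm loc}$, and
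$$\nabla w=-\beta w\nabla V_\eta,\qquad \Delta w=(\beta^2|\nabla V_\eta|^2-\beta\kappa\rho)\,w .$$
The first formula and (G3) give (2). Integrate the second against $\psi(x)\,dx\,\nu(d\eta)$ with $\psi\in C_c^\infty$. The left side becomes $\rho\int\Delta\psi=0$, which gives (3).

(4) Let $s_r$ be the uniform probability measure on the sphere of radius $r$. By Newton's theorem, the truncated sum equals $-\nabla V_\eta+\nabla V_\eta*s_r$. Since $d\ge2$, the Fourier transform of $s_r$ tends to zero away from the origin. The mean ergodic theorem therefore gives $\nabla V*s_r\to\xi=0$ in $L^1_{\rm loc}(dx\otimes\mu)$.

Removing one particle does not change this field on a given ball once $r$ is large. So $\nabla V_\eta*s_r\to0$ locally in measure for $dx\otimes\nu$, and hence for $\mu^1$. ∎

**Proposition 4.2.** *The Ginibre process is an ergodic Coulomb gas with $d=\beta=2$ and $\rho=1/\pi$. Ergodic Coulomb gases exist for all $d\ge2$ and $\rho,\beta>0$.*

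*Proof for Ginibre.* The process is mixing. Let $F_r(x)=\sum_{0<|x-y|<r}(x-y)/|x-y|^2$. By [O12, Lemma 7.2 and Theorem 6.1], $F_r$ converges both in $L^1_{\rm loc}(dx\otimes\mu)$ and in $L^2_{\rm loc}(\mu^1)$, and twice the second limit is the logarithmic derivative.

Each $F_r$ is curl-free, with divergence $2\pi(\omega-\omega*s_r)$. So the first limit is a field $-\nabla V$ satisfying (G1) and (G2). The sums in (4.1) are averages of the $F_r$. Hence $\xi=0$, and the second limit is $-\nabla V_\eta(x)$.

Disintegrate $\mu^1$ as $\gamma_\eta(dx)\,\nu'(d\eta)$. The integration by parts formula says that $\nabla\gamma_\eta=-2\gamma_\eta\nabla V_\eta$. Thus $e^{2V_\eta}\gamma_\eta$ is a multiple of Lebesgue measure on the connected set $\mathbb R^2\setminus\eta$. Since the process is simple, this is (G3).

*Proof of existence.* Take $N=n^d$ particles on a cubic torus of volume $N/\rho$. Let $G$ be the zero-mean Green function, with $-\Delta G=\kappa(\delta_0-\rho/N)$. By scaling, $G=g+c_N+o(1)$ locally in $C^1$, for some constants $c_N$. Consider the Gibbs measure at inverse temperature $\beta$ of $H_N=\sum_{i<j}G(x_i-x_j)$, and put $V_N=\sum_iG(\cdot-x_i)$.

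As a trial state, put one uniform particle in each of $N$ equal cubes. After symmetrization, this state has relative entropy at most $N$. Because $\int G=0$, its mean energy is $-Nc_N/2+O(N)$. The Gibbs variational principle gives $\mathbb EH_N\le-Nc_N/2+CN$.

By (2.1), $G*\varphi*\varphi\le G+C/N$. Therefore
$$\kappa^{-1}\int|\nabla V_N*\varphi|^2=\sum_{i,j}G*\varphi*\varphi(x_i-x_j)\le2H_N+Nc_N+CN .$$
So $\mathbb E|\nabla V_N*\varphi(0)|^2\le C$. By the Poisson equation, local particle counts are bounded in $L^2$. By elliptic regularity, the pairs $(\omega_N,\nabla V_N*\varphi)$ are tight for vague and locally uniform convergence. For any limit point $(\omega,\nabla\Phi)$, the potential $V=\Phi+h*\omega$ satisfies (G1) and (G2).

To obtain (G3), normalize $V_\eta*\varphi(0)=0$ and put $w=e^{-\beta V_\eta}$. On the torus, where removing $x$ subtracts $G(\cdot-x)$, the measure
$$\frac{w(z)}{1+w(x)+w(z)}\,\mu^1(dx,d\eta)\,dz$$
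is symmetric in $(x,z)$. The weight is bounded and continuous in the data, and the counts are uniformly integrable. So the symmetry passes to the limit. Disintegrating in $\eta$ gives (G3).

Finally, the ergodic component of $\omega$ is the limit of its spatial averages, and this limit is unchanged by finite modifications. So (G1)–(G3) hold for almost every ergodic component. ∎

For the related infinite-volume limits of confined Coulomb gases and their DLR equations, see [AS, L].

## 5. The exchange inequality

For $e\in\mathbb R^d$ and $f\in\mathcal C$, define
$$Q(e,f)=\mathbb E_0\Big[|e+\nabla_0f|^2+\sum_{y\in\eta}|\nabla_yf|^2\Big].$$
Section 6 shows that $e\cdot De=\inf_fQ(e,f)$. For $x\in\omega$, put
$$u(x,\omega)=e\cdot x+f(\tau_x(\omega\setminus x)).$$

We first show that a random segment typically avoids the singularity of $h$. This is where $d\ge2$ is essential.

**Lemma 5.1.** *Let $v\ne0$. Let $\Theta$ be a random vector whose direction has a density at most $C$ on the sphere. Then*
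$$\mathbb E\sup_{t\in\mathbb R}h(v+t\Theta)\le C'\big(h(v)+(1+|v|)^{1-d}\big).$$

*Proof.* Regard $h$ and $g$ as functions of the radius. The left side is at most a constant times
$$\int_0^{\pi/2}h(|v|\sin\theta)\sin^{d-2}\theta\,d\theta .$$
If $|v|\ge2$, the substitution $s=|v|\sin\theta$ bounds this by $C|v|^{1-d}\int_0^1h(s)s^{d-2}ds$, and the last integral is finite.

If $|v|<2$, use $|h-g|\le C$ on $B_2$. We have $g(|v|\sin\theta)=g(|v|)-\log\sin\theta$ for $d=2$, and $g(|v|\sin\theta)=g(|v|)\sin^{2-d}\theta$ for $d\ge3$. In both cases the integral is at most $C(1+h(v))$. ∎

Put $\mathcal N(\eta)=1+\sum_{y\in\eta}e^{-|y|}$.

**Proposition 5.2.** *There is a random variable $\Gamma\ge0$ with $\mathbb E\Gamma\le CQ(e,f)$ such that, almost surely, for all $R\ge1$ and all $x,y\in\omega\cap B_R$,*
$$|u(x,\omega)-u(y,\omega)|^2\le\mathcal N(\omega)\,e^{C\beta\Lambda}\,\Gamma,\qquad\text{where }\Lambda=I(x)+I(y)+R+\operatorname{osc}_{B_{20R}}\Phi .$$

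*Proof.* Assume $x\ne y$. Put $\eta=\omega\setminus\{x,y\}$, $P=(x,y)$ and $P'=(y,x)$. For $Z=(z_1,z_2)\in\mathbb R^{2d}$, let
$$U_\eta(Z)=u(z_1,\eta\cup\{z_1,z_2\}).$$
We must bound $U_\eta(P)-U_\eta(P')$. We join $P$ to $P'$ by the two segments $[P,M]$ and $[M,P']$, where $M$ is uniform in $\Omega=B_R\times B_R$.

*Step 1: the barrier.* Test the equation $\omega*\varphi=\rho-\Delta\Phi/\kappa$ against a smooth cutoff at scale $s\ge1$. This gives
$$\omega(B_s(x))\le C\big(s^d+s^{d-2}\operatorname{osc}_{B_{3s}(x)}\Phi\big).$$
Summing over dyadic $s\le6R$,
$$\sum_{z\in\omega\cap B_{R+1}}(1+|z-x|)^{1-d}\le C\big(R+\operatorname{osc}_{B_{20R}}\Phi\big). \tag{5.1}$$
The same holds with $y$ in place of $x$.

Along either segment, each of $z_1$, $z_2$ and $z_1-z_2$ moves on a line. Its total displacement has density at most $|B_R|^{-1}1_{B_{4R}}$, so its direction has density at most $C$. Only points of $\eta\cap B_{R+1}$ contribute to $A(Z|\eta)$. Applying Lemma 5.1 to each term of $A$ and using (5.1), we get
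$$\frac1{|\Omega|}\int_\Omega\ \sup_{Z\in[P,M]\cup[M,P']}A(Z|\eta)\,dM\le C\Lambda .$$

By (2.2) and the bound $|\tilde g|\le CR$ on $B_{2R}$, every $Z\in\Omega$ satisfies
$$H(Z|\eta)-H(P|\eta)\le A(Z|\eta)+2\operatorname{osc}_{B_R}\Phi+CR .$$
By Markov's inequality, for at least half of the points $M$ both segments lie in the set
$$\Omega'=\{Z\in\Omega:\ H(Z|\eta)-H(P|\eta)\le C\Lambda\}.$$

*Step 2: averaging over paths.* For $F\ge0$, polar coordinates around $P$ in the convex set $\Omega$ give
$$\frac1{|\Omega|}\int_\Omega dM\int_{[P,M]}F\,d\ell\le C\int_\Omega F(Z)\,|Z-P|^{1-2d}\,dZ .$$
Put $K(P,Z)=|Z-P|^{1-2d}+|Z-P'|^{1-2d}$. Averaging over the good points $M$ from Step 1,
$$|U_\eta(P)-U_\eta(P')|\le C\int_{\Omega'}|\nabla U_\eta(Z)|\,K(P,Z)\,dZ .$$
Since $\int_\Omega K\,dZ\le CR$, Cauchy–Schwarz and the definition of $\Omega'$ yield
$$|U_\eta(P)-U_\eta(P')|^2\le e^{C\beta\Lambda}\int_\Omega|\nabla U_\eta(Z)|^2K(P,Z)\,e^{-\beta[H(Z|\eta)-H(P|\eta)]}\,dZ. \tag{5.2}$$

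*Step 3: the variable $\Gamma$.* Let $\vartheta(Z)=e^{-|z_1|-|z_2|}$. Define
$$\Gamma=\sum_{P\in\omega^{(2)}}\frac{\vartheta(P)}{\mathcal N(\eta)}\int_{\mathbb R^{2d}}\vartheta(Z)\,|\nabla U_\eta(Z)|^2K(P,Z)\,e^{-\beta[H(Z|\eta)-H(P|\eta)]}\,dZ,$$
where $\eta=\omega\setminus P$ in each term. For $P,Z\in\Omega$ we have $\vartheta(P)\vartheta(Z)\ge e^{-4R}$, and also $\mathcal N(\eta)\le\mathcal N(\omega)$. So (5.2) gives the stated pointwise bound.

Since $\sup_Z\int\vartheta(P)K(P,Z)\,dP<\infty$, identity (2.3) with $k=2$ gives
$$\mathbb E\Gamma\le C\,\mathbb E\sum_{z_1\in\omega}e^{-|z_1|}\sum_{z_2\in\omega\setminus z_1}\frac{e^{-|z_2|}}{\mathcal N(\omega\setminus\{z_1,z_2\})}\Big(|\nabla_{z_1}u(z_1,\omega)|^2+|\nabla_{z_2}u(z_1,\omega)|^2\Big).$$
Here $\nabla_{z_j}$ is the gradient in the position of the particle $z_j$. Each denominator is at least $\sum_{z\in\omega\setminus z_1}e^{-|z|}$, so the weights in the inner sum add up to at most $1$. Campbell's formula now gives $\mathbb E\Gamma\le CQ(e,f)$. ∎

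**Theorem 5.3.** *For every Coulomb gas, every $e\in\mathbb R^d$ and every $f\in\mathcal C$,*
$$Q(e,f)\ge e^{-C\beta}|e|^2 .$$

*Proof.* By homogeneity, assume $|e|=1$. Let $p(a)\in\omega$ attain the minimum in $m(a)$, with ties broken lexicographically. The field $a\mapsto u(p(a),\omega)-e\cdot a$ is stationary, and it is integrable by Proposition 3.2. Hence
$$\mathbb E\big[u(p(e),\omega)-u(p(0),\omega)\big]=1. \tag{5.3}$$

Apply Proposition 5.2 with $x=p(0)$, $y=p(e)$, and $R$ the least integer exceeding $|x|$ and $|y|$. By the definition of $m$,
$$I(x)+I(y)+R^2\le C\big(1+m(0)+m(e)\big).$$
Also $\operatorname{osc}_{B_{20R}}\Phi\le R^2+T$, where $T=\sup_{n\in\mathbb N}(\operatorname{osc}_{B_{20n}}\Phi-n^2)$. By Proposition 3.2,
$$\mathbb Ee^{\lambda\beta T}\le\sum_{n\ge1}e^{-\lambda\beta n^2}(40n)^{C_\lambda\beta}\le e^{C'_\lambda\beta}.$$
Hölder's inequality then gives $\mathbb Ee^{\lambda\beta\Lambda}\le e^{C_\lambda\beta}$ for every $\lambda$. By Lemma 3.1, $\mathbb E\mathcal N(\omega)^2\le e^{C\beta}$. Therefore (5.3) and Cauchy–Schwarz give
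$$1\le\mathbb E\big[\mathcal N(\omega)e^{C\beta\Lambda}\big]\cdot\mathbb E\Gamma\le e^{C'\beta}\,Q(e,f).\qquad∎$$

The locality of $f$ played no role in this section.

## 6. The dynamics: proof of Theorem A

### Construction

We use [O12, Theorem 2.6 and Lemmas 3.1–3.2], whose hypotheses are as follows.

* (A.1) The correlation functions are locally bounded.
* (A.2) The drift is half the logarithmic derivative and lies in $L^2_{\rm loc}(\mu^1)$.
* (A.3) The gradient forms with $k$ labelled particles are closable, for all $k\ge0$.
* (A.4) The configurations that are finite or have a multiple point form a set of capacity zero.
* (A.5) The intensity satisfies a growth bound, which is automatic when it is constant.

The conclusion is that the equation has a solution for $\mu$-almost every initial configuration and every labelling. Moreover, for each $i$, the process $(X^i_t,\sum_{j\ne i}\delta_{X^j_t})$ is the conservative $\mu^1$-symmetric diffusion associated with the closure of
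$$\mathcal E^1(U)=\frac12\int\Big(|\nabla_xU|^2+\sum_{y\in\eta}|\nabla_yU|^2\Big)d\mu^1,\qquad U\in C_c^\infty(\mathbb R^d)\otimes\mathcal C .$$
(The boundedness conditions in $\mathcal C$ do not affect the closure, by a smooth cutoff in the local particle number.)

Conditions (A.1) and (A.2) follow from Lemmas 3.1 and 4.1. For (A.3), integration by parts shows that each form comes from a symmetric operator on its core. This operator takes values in $L^2$, because $b\in L^p$ with $p>2$ and the counts have all moments. Such forms are closable.

For (A.4), take nonnegative $\psi,\psi_0\in C_c^\infty$, with $\psi_0$ supported in $B_1$ and equal to $1$ near $0$. The function $1\wedge\sum_{x\ne y}\psi(x)\psi_0(x-y)$ equals $1$ near any configuration with a multiple point in $\{\psi>1\}$. By Lemma 3.1, its form norm is at most $C_\psi\|\psi_0\|_{H^1}$. This can be made arbitrarily small because $d\ge2$.

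Next, the function $1\wedge(2-4\,\omega*\varphi_r(a)/\rho)^+$ equals $1$ near any configuration with no point in $B_r(a)$. Its form norm does not depend on $a$ and tends to $0$ as $r\to\infty$. Taking $a$ far away shows that the configurations contained in any given ball have capacity zero. This proves (A.4).

### The environment process

Write $X_t$ for the tagged particle and $\eta_t$ for the other particles as seen from it. In these coordinates $\mu^1=\rho\,dx\otimes\mu_0$. The form $\mathcal E^1$, and hence its semigroup, is invariant under translations of $x$. We may therefore take $X_0=0$ and $\eta_0\sim\mu_0$.

Then $\eta_t$ is a stationary reversible Markov process in the filtration of $(X,\eta)$. For each $t$, the reversed path $(X_{t-s}-X_t,\eta_{t-s})_{s\le t}$ has the same law as $(X_s,\eta_s)_{s\le t}$. Also
$$X_t=W_t+J_t,\qquad J_t=\int_0^tv(\eta_s)\,ds,\qquad v=\tfrac\beta2b .$$

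Let $P_t$ be the semigroup of $\eta_t$ on $L^2(\mu_0)$. Its Dirichlet form is
$$\mathcal E(f)=\lim_{t\downarrow0}\frac1{2t}\,\mathbb E\big(f(\eta_t)-f(\eta_0)\big)^2 .$$

**Lemma 6.1.** *$\mathcal C$ is a form core for $\mathcal E$, and $2\mathcal E(f)=Q(0,f)$ for $f\in\mathcal C$.*

*Proof.* By vague continuity of the paths and Dini's theorem, only finitely many particles visit a bounded set in bounded time. So Itô's formula applies to $f(\eta_t)$. The drift term is in $L^2(\mu_0)$ by Lemma 4.1(1), and the martingale term has variance $tQ(0,f)$. This gives the formula.

Bounded functions are dense in the form domain, so it suffices to approximate a bounded $f$ with $\mathcal E(f)<\infty$. Take $\psi\in C_c^\infty$ with $\int\psi=1$, and put $U(x,\eta)=\psi(x)f(\eta)$ in the moving coordinates. Since $\mathbb E|X_t|^2\le Ct$ for $t\le1$,
$$\int\mathbb E\big(U(x+X_t,\eta_t)-U(x,\eta_0)\big)^2dx=O(t).$$
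So $U$ is in the domain of $\mathcal E^1$, and it is a limit in form norm of core functions $U_n$. After multiplying by a fixed cutoff in $x$, we may assume that $U$ and all the $U_n$ vanish for $x$ outside one ball $B$.

Put $f_n(\eta)=\int U_n(x,\eta)\,dx$, which belongs to $\mathcal C$, and put $F=U_n-U$. Then
$$(f_n-f)(\eta_t)-(f_n-f)(\eta_0)=\int\big[F(x+X_t,\eta_t)-F(x,\eta_0)\big]\,dx .$$
The integrand vanishes outside a set of volume at most $2|B|$. Cauchy–Schwarz gives
$$\mathcal E(f_n-f)\le2|B|\rho^{-1}\mathcal E^1(U_n-U)\to0 .$$
In the same way, $f_n\to f$ in $L^2(\mu_0)$. ∎

**Lemma 6.2.** *If $\mu$ is ergodic under translations, then $\eta_t$ is ergodic.*

*Proof.* Suppose $\mathcal E(f)=0$, and take $f_n\in\mathcal C$ converging to $f$ in form norm. Apply Proposition 5.2 to $f_n$ with $e=0$. Along a subsequence, almost surely, $\Gamma_n\to0$ and $f_n(\tau_x(\omega\setminus x))\to f(\tau_x(\omega\setminus x))$ for all $x\in\omega$.

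Hence $f(\tau_x(\omega\setminus x))$ does not depend on $x\in\omega$. The common value is a translation-invariant function of $\omega$, so it is constant. ∎

### Conclusion

For $\psi\in L^2(\mu_0)$, the spectral theorem and Lemma 6.1 give
$$\|\psi\|_{-1}^2:=\int_0^\infty\langle\psi,P_s\psi\rangle\,ds=\sup_{f\in\mathcal C}\big(2\langle\psi,f\rangle-\mathcal E(f)\big).$$
By (4.2), $Q(e,f)=|e|^2-4\langle e\cdot v,f\rangle+2\mathcal E(f)$. Since $Q\ge0$, the norm $\|e\cdot v\|_{-1}$ is finite. Define $D$ by
$$e\cdot De=|e|^2-2\|e\cdot v\|_{-1}^2=\inf_{f\in\mathcal C}Q(e,f). \tag{6.1}$$
Theorem 5.3 gives $e^{-C\beta}\mathrm{Id}\le D\le\mathrm{Id}$.

Under time reversal, $X_t$ is odd and $J_t$ is even, so they are orthogonal. From $W_t=X_t-J_t$ we get
$$\frac1t\,\mathbb E(e\cdot X_t)^2=|e|^2-2\int_0^t\Big(1-\frac st\Big)\langle e\cdot v,P_s(e\cdot v)\rangle\,ds .$$
The inner product is nonnegative, so the right side decreases to $e\cdot De$. This proves part 2.

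For part 1 we use [KV, Theorem 1.8]. It applies to a stationary, ergodic, reversible Markov process and a square-integrable function of finite $\|\cdot\|_{-1}$ norm. It gives $J_t=M_t+R_t$, where $M$ is a square-integrable martingale additive functional,
$$\mathbb E|R_t|^2=o(t),\qquad\text{and}\qquad t^{-1/2}\sup_{s\le t}|R_s|\to0\ \text{ in probability}.$$

Thus $X-R=W+M$ is a square-integrable martingale with stationary ergodic increments. By part 2, its covariance per unit time is $D$. The martingale invariance principle gives convergence to Brownian motion with covariance $D$, conditionally on $\eta_0$, in $\mu_0$-probability (see also [DFGW, §2]).

Finally, for any measurable labelling, the law of $(X^i_0,\sum_{j\ne i}\delta_{X^j_0})$ is dominated by $\mu^1$. So the convergence holds for each labelled particle in $\mu$-probability. Theorem A is proved. ∎

## 7. The Ginibre bound: proof of Theorem B

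We bound the infimum in (6.1) directly, without the exchange inequality. Identify $\mathbb R^2$ with $\mathbb C$, and regard $b$ as complex valued. We use three facts.

* $\mu_0$ is determinantal with kernel $\pi^{-1}(e^{z\bar z'}-1)e^{-(|z|^2+|z'|^2)/2}$ [ST, Theorem 1.7].
* $\mu_0$ is rotation invariant, and $b(e^{i\theta}\eta)=e^{i\theta}b(\eta)$.
* $\mathbb E_0|b|^2=1$, by Lemma 4.1(3).

We also use Hörmander's estimate [H] in one variable. Let $\psi$ be smooth on $\mathbb C$ with $\partial\bar\partial\psi>0$, and let $\Pi$ be the orthogonal projection of $L^2(e^{-\psi})$ onto the entire functions. Then for $F\in L^2(e^{-\psi})\cap C^1$,
$$\int|F-\Pi F|^2e^{-\psi}\le\int\frac{|\bar\partial F|^2}{\partial\bar\partial\psi}\,e^{-\psi}. \tag{7.1}$$

**Lemma 7.1.** *Let $f\in\mathcal C$ be complex valued, with $f(e^{i\theta}\eta)=e^{i\theta}f(\eta)$ for all $\theta$. Then*
$$\mathbb E_0|f|^2\le\mathbb E_0\sum_{y\in\eta}|\bar\partial_yf|^2 .$$

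*Proof.* Take $\psi(z)=(n+2)\log(1+|z|^2/n)$. Then $\partial\bar\partial\psi\ge(1+|z|^2/n)^{-2}$, and the entire functions in $L^2(e^{-\psi})$ are the polynomials of degree at most $n$.

Let $\Psi=\det(z_j^{\,l})_{j,l=1}^n$. Let $\mathbb E^{(n)}$ denote expectation for $n$ points with density proportional to $|\Psi|^2\prod_je^{-\psi(z_j)}$.

The function $F=f\Psi$ is antisymmetric. Under a common rotation of the variables it has degree $n(n+1)/2+1$. Let $\Pi_j$ be $\Pi$ acting on $z_j$. The projection $\Pi_1\cdots\Pi_n$ preserves both properties, and it maps $F$ to a polynomial of degree at most $n$ in each variable.

Each monomial of such an antisymmetric polynomial has distinct exponents in $\{0,\dots,n\}$. Its total degree is therefore at most $n(n+1)/2$. Hence $\Pi_1\cdots\Pi_nF=0$.

The $\Pi_j$ are commuting orthogonal projections, so $\|F\|^2\le\sum_j\|F-\Pi_jF\|^2$. Since $\bar\partial_jF=\Psi\,\bar\partial_jf$, estimate (7.1) gives
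$$\mathbb E^{(n)}|f|^2\le\mathbb E^{(n)}\sum_y\big(1+|y|^2/n\big)^2|\bar\partial_yf|^2. \tag{7.2}$$

The $n$-point process is determinantal with kernel $e^{-(\psi(z)+\psi(z'))/2}\sum_{l=1}^n(z\bar z')^l/a_{l,n}$, where
$$a_{l,n}=\int|z|^{2l}e^{-\psi}=\pi\,l!\,\frac{n^{l+1}(n-l)!}{(n+1)!}.$$
We have $a_{l,n}\ge\pi\,l!/2$, and $a_{l,n}\to\pi\,l!$ as $n\to\infty$. So the kernels converge locally uniformly to the kernel of $\mu_0$. On each compact set the laws therefore converge, and the counts are uniformly integrable. Since $f$ is local, we can let $n\to\infty$ in (7.2). ∎

*Proof of Theorem B.* By rotation invariance, $D=\sigma^2\mathrm{Id}$. Since $v=b\ne0$, formula (6.1) gives $\sigma^2<1$.

Let $f_1,f_2\in\mathcal C$ be real. Put $f=f_1+if_2$ and $\alpha=\mathbb E_0[f\bar b]$. By (4.2), with $e_1,e_2$ the coordinate vectors,
$$Q(e_1,f_1)+Q(e_2,f_2)=2-4\operatorname{Re}\alpha+\mathbb E_0|\nabla_0f|^2+\mathbb E_0\sum_y|\nabla_yf|^2. \tag{7.3}$$
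We bound the last two terms using the identity $|\nabla F|^2=2|\partial F|^2+2|\bar\partial F|^2$.

For the tagged particle, (4.2) gives $\mathbb E_0\partial_0f=-\alpha$. Hence
$$\mathbb E_0|\nabla_0f|^2\ge2|\alpha|^2 .$$

For the other particles, put $\hat f(\eta)=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}f(e^{i\theta}\eta)\,d\theta$. By rotation covariance of $b$, we have $\alpha=\mathbb E_0[\hat f\,\bar b]$. Now use, in turn, $\mathbb E_0|b|^2=1$, Lemma 7.1, and Jensen's inequality with rotation invariance:
$$|\alpha|^2\le\mathbb E_0|\hat f|^2\le\mathbb E_0\sum_y|\bar\partial_y\hat f|^2\le\mathbb E_0\sum_y|\bar\partial_yf|^2\le\frac12\,\mathbb E_0\sum_y|\nabla_yf|^2 .$$

Thus (7.3) is at least
$$2-4|\alpha|+4|\alpha|^2=1+(1-2|\alpha|)^2\ge1 .$$
By (6.1), $2\sigma^2\ge1$. The bounds on $\mathbb E|X_t|^2$ follow from the mean-square formula in Section 6. ∎
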